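\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}

\title{Higher levels of fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
The $d$-th level of a field is the least number of $d$-th powers with sum $-1$.
For $d=2$, its finite values are the powers of $2$ (Pfister, 1965).
We determine its values for $d=4$, and for every $d$ divisible by $4$:
all positive integers occur.
The value $n\geq2$ is taken by the function field of the real hypersurface
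$x_0^d+\dots+x_n^d=0$.
We also show that, for every even $d$, each positive integer is the $d$-th
Pythagoras number of a real field.

\bigskip
\noindent
{\bf Niveaux sup\'erieurs des corps.}
Le $d$-i\`eme niveau d'un corps est le plus petit nombre de puissances $d$-i\`emes
de somme $-1$.
Pour $d=2$, ses valeurs finies sont les puissances de $2$ (Pfister, 1965).
Nous d\'eterminons ses valeurs pour $d=4$, et pour tout $d$ divisible par $4$~:
tous les entiers strictement positifs apparaissent.
La valeur $n\geq2$ est atteinte par le corps des fonctions de l'hypersurface r\'eelle
$x_0^d+\dots+x_n^d=0$.
Nous montrons aussi que, pour tout $d$ pair, chaque entier strictement positif est le
$d$-i\`eme nombre de Pythagore d'un corps r\'eel.
\end{abstract}

\maketitle

Theorem \ref{main}, at the end of this note, answers for the exponents $d$ divisible by $4$
the question of which integers are $d$-th levels of fields
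(see \cite{survey} and \cite{KoMi} for the history of levels and of their higher analogues).

For a field $F$ and an even integer $d\geq2$, the {\em $d$-th level} $s_d(F)$ is the least $n$
such that $-1$ is a sum of $n$ $d$-th powers in $F$.
The {\em $d$-th Pythagoras number} $p_d(F)$ is the least $n$ such that every sum of $d$-th
powers in $F$ is a sum of $n$ of them.
Either number is $\infty$ if there is no such $n$.
Zero summands are allowed, and $s_d(F)\leq s_{d'}(F)$ when $d$ divides $d'$.
Note that $s_d(F)\geq n$ if and only if the form $z_1^d+\dots+z_n^d$ has no non-trivial zero
over $F$.
Our reference for quadratic forms is \cite{Lam}, and for Stiefel--Whitney classes \cite{MS}.
All cohomology is taken with coefficients in $\Z/2\Z$.

Our lower bounds for levels come from a topological invariant of real varieties.
Let $X$ be a non-empty smooth projective variety over $\R$ with $X(\R)=\emptyset$.
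Complex conjugation $\sigma$ acts freely on $X(\C)$.
The quotient $M_X:=X(\C)/\sigma$ is a closed manifold of dimension $2\dim X$, connected if
$X$ is irreducible.
Let $\omega_X\in H^1(M_X)$ be the class of the double covering $X(\C)\to M_X$.
It is compatible with pull-backs along morphisms of such varieties.
The {\em height} of $X$ is
$$
h(X):=\max\{m\geq0\;|\;\omega_X^m\ne0\}\leq 2\dim X.
$$

The idea of bounding levels by means of free involutions is due to Dai, Lam and Peng
\cite{DLP}, who used the Borsuk--Ulam theorem to construct commutative rings of any given
ordinary level.
The powers of $\omega_X$ are related to sums of squares in $\R(X)$ in the work of Benoist
\cite{Benoist} and of Benoist and Wittenberg \cite{BW}.
We apply them to sums of fourth powers.
The passage from varieties to their function fields is made by the following standard
degree argument.

\begin{prop}
\label{monotone}
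Let $X$ and $Y$ be smooth projective varieties over $\R$ without real points, with $X$
irreducible.
If $Y$ has a point over a finite extension $L/\R(X)$ of odd degree, then $h(X)\leq h(Y)$.
\end{prop}

\begin{proof}
The point defines a rational map to $Y$ from the normalization of $X$ in $L$.
Resolving the singularities of the closure of its graph, we obtain an irreducible smooth
projective variety $Z$ with function field $L$, a morphism $\pi\colon Z\to X$ inducing the
extension $L/\R(X)$, and a morphism $f\colon Z\to Y$.
The variety $Z$ has no real points, since $X$ has none.

The closed connected manifolds $M_Z$ and $M_X$ have the same dimension.
The morphism $\pi$ is finite and \'etale over a dense open subset $U\subset X$, so that
$M_Z\to M_X$ is a covering with $[L:\R(X)]$ sheets over $U(\C)/\sigma$.
Its degree modulo $2$ is therefore $1$, that is, $\pi^*$ is an isomorphism in the top degree.

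Put $m:=h(X)$.
By Poincar\'e duality, there is a class $\beta$ such that $\omega_X^m\cdot\beta$ is the
non-zero class of top degree on $M_X$.
Then
$$
f^*(\omega_Y^m)\cdot\pi^*(\beta)=\omega_Z^m\cdot\pi^*(\beta)=\pi^*(\omega_X^m\cdot\beta)\ne0,
$$
whence $\omega_Y^m\ne0$.
\end{proof}

The next lemma is responsible for the difference between squares and fourth powers.

\begin{lemma}
\label{square}
Let $X$ be a smooth projective variety over $\R$ without real points.
Let $\Lambda$ be a complex line bundle on $X(\C)$ with an involution which covers $\sigma$ and
is antilinear on the fibres.
Then the real plane bundle $(\Lambda\otimes_\C\Lambda)/\sigma$ on $M_X$ has total
Stiefel--Whitney class $1+\omega_X$.
\end{lemma}

\begin{proof}
Consider the real plane bundle $P:=\Lambda/\sigma$ on $M_X$.
The involution reverses the complex orientation of the fibres of $\Lambda$.
Hence the orientation covering of $P$ is $X(\C)\to M_X$, and $w_1(P)=\omega_X$.

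Choose a hermitian metric on $\Lambda$ whose norm is invariant under the involution.
The symmetric $\R$-bilinear map
$(u,v)\mapsto(u\otimes v,\ \Re\langle u,v\rangle)$
induces a homomorphism of real bundles
$$
\Sym^2_\R P\to\big((\Lambda\otimes_\C\Lambda)/\sigma\big)\oplus\R.
$$
It is an isomorphism.
Indeed, on a fibre identified with $\C$, it takes the pairs $(1,1)$, $(1,i)$, $(i,i)$ to the
elements $(1,1)$, $(i,0)$, $(-1,1)$, which form a basis of $\C\oplus\R$.

By the splitting principle, we may compute the total class of $\Sym^2_\R P$ as if $P$ were a
sum of two real line bundles $\lambda$ and $\mu$.
In that case $\Sym^2_\R P=\lambda^{\otimes2}\oplus(\lambda\otimes\mu)\oplus\mu^{\otimes2}$,
and the two outer summands are trivial.
Thus $w(\Sym^2_\R P)=1+w_1(P)=1+\omega_X$.
\end{proof}

We now turn to Fermat hypersurfaces.
For $n\geq1$ and even $d$, let $X_{n,d}\subset\PP^n_\R$ be given by
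$$
x_0^d+x_1^d+\dots+x_n^d=0.
$$
This variety is smooth of dimension $n-1$ and has no real points.
It is geometrically irreducible if $n\geq2$.
It has a point over a field $L\supset\R$ if and only if $s_d(L)\leq n$.

\begin{prop}
\label{height}
For every even $d$ one has $h(X_{n,d})\geq n-1$.
If $d$ is divisible by $4$, then $h(X_{n,d})=n-1$.
\end{prop}

\begin{proof}
For the inequality we use a sphere contained in the join which Pham \cite{Pham} attached to an
affine Fermat hypersurface.
Fix $\zeta\in\C$ with $\zeta^d=-1$.
Define a continuous map $g\colon\R\to\C$ by $g(t):=|t|\zeta$ for $t\geq0$ and
$g(t):=|t|\bar\zeta$ for $t\leq0$.
Then $g(t)^d=-t^d$ and $g(-t)=\overline{g(t)}$.
On the sphere $S:=\{t\in\R^n\;|\;t_1^d+\dots+t_n^d=1\}$ we get a map
$$
S\to X_{n,d}(\C),\qquad t\mapsto[1:g(t_1):\dots:g(t_n)],
$$
which carries the antipodal involution to $\sigma$.
The class $\omega_{X_{n,d}}$ thus pulls back to the class of the covering
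$S\to S/\{\pm1\}\simeq\PP^{n-1}(\R)$.
The $(n-1)$-th power of the latter class is non-zero.

Suppose that $4$ divides $d$.
Raising the coordinates to the power $d/4$ is a morphism $X_{n,d}\to X_{n,4}$, so it suffices
to show that $\omega_X^n=0$ for $X:=X_{n,4}$.
Let $\Lambda\subset X(\C)\times\C^{n+1}$ be the tautological line bundle, with the involution
given by complex conjugation.
Consider the map
$$
\theta\colon\Lambda\otimes_\C\Lambda\to\C^{n+1},\qquad
u\otimes v\mapsto(u_0v_0,\dots,u_nv_n).
$$
It commutes with conjugation, and it identifies the fibre over $[x_0:\dots:x_n]$ with the
complex line spanned by $(x_0^2,\dots,x_n^2)$.
Every vector $y$ on this line satisfies $y_0^2+\dots+y_n^2=0$, so the line contains no
non-zero purely imaginary vector.
It follows that $\Re\circ\,\theta\colon\Lambda\otimes_\C\Lambda\to\R^{n+1}$ is injective on
every fibre.
Being invariant under the involution, this map embeds $(\Lambda\otimes_\C\Lambda)/\sigma$ in
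the trivial real bundle of rank $n+1$ on $M_X$.
By Lemma \ref{square}, the quotient bundle has total Stiefel--Whitney class
$$
(1+\omega_X)^{-1}=1+\omega_X+\omega_X^2+\cdots.
$$
Its rank is $n-1$, and so $\omega_X^n=0$.
\end{proof}

\begin{cor}
\label{bound}
Let $X$ be an irreducible smooth projective variety over $\R$ without real points, and let
$L/\R(X)$ be a finite extension of odd degree.
Then
$$
s_4(L)\geq h(X)+1\qquad\text{and}\qquad s_2(L)\geq h(X)/2+1.
$$
\end{cor}

\begin{proof}
If $s_4(L)\leq s$, then $X_{s,4}$ has an $L$-point, and $h(X)\leq h(X_{s,4})=s-1$ by
Propositions \ref{monotone} and \ref{height}.
If $s_2(L)\leq s$, then in the same way $h(X)\leq h(X_{s,2})\leq2\dim X_{s,2}=2s-2$.
\end{proof}

\begin{cor}
\label{fermat}
Let $n\geq2$, let $d$ be divisible by $4$, and let $L/\R(X_{n,d})$ be a finite extension of
odd degree.
Then $s_4(L)=s_d(L)=n$, and $s_2(L)$ is the largest power of $2$ not exceeding $n$.
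\end{cor}

\begin{proof}
The equation of $X_{n,d}$ shows that $s_2(L)\leq s_4(L)\leq s_d(L)\leq n$.
Proposition \ref{height} and Corollary \ref{bound} give $s_4(L)\geq n$ and $s_2(L)>n/2$.
Finally, $s_2(L)$ is a power of $2$ by Pfister's theorem \cite{Pfister}.
\end{proof}

\begin{rem}
\label{six}
The divisibility of $d$ by $4$ is essential for this argument.
Let $d\equiv2\pmod4$, and let $F$ be a field of characteristic $0$ with $s_2(F)<\infty$.
Any polynomial $T^{d/2}-y$ has an irreducible factor of odd degree.
Hence finitely many given squares of $F$ become $d$-th powers in some extension $L/F$ of odd
degree.
As $s_2(L)=s_2(F)$ by Springer's theorem, $L$ can be chosen with $s_d(L)=s_2(F)$.
A lower bound for $s_d(F)$ which survives extensions of odd degree therefore never exceeds
$s_2(F)$.
We do not determine the possible $d$-th levels for $d=6,10,14,\dots$.
\end{rem}

Pfister's theorem rests on the fact that a product of two sums of $2^k$ squares is a sum of
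$2^k$ squares.
Corollary \ref{fermat} excludes such an identity for any number of fourth powers, even when
one factor has only two terms.

\begin{cor}
\label{identity}
If $d$ is divisible by $4$ and $n\geq1$, then $(1+y^d)(x_1^d+\dots+x_n^d)$ is not a sum of
$n$ $d$-th powers in the field $\R(x_1,\dots,x_n,y)$.
\end{cor}

\begin{proof}
Assume that this polynomial equals $f_1^d+\dots+f_n^d$.
The field $K:=\R(X_{n+1,d})$ has $d$-th level $n+1$.
Given $a_1,\dots,a_n,b\in K$, choose a valuation on $K(x_1,\dots,x_n,y)$, trivial on $K$ and
with residue field $K$, for which $x_i$ has residue $a_i$ and $y$ has residue $b$.
All the $f_i$ lie in the valuation ring: otherwise, dividing by an $f_j$ of least value, we
would get a non-trivial zero of $z_1^d+\dots+z_n^d$ over $K$.
Taking residues, we see that the set $\Sigma$ of sums of $n$ $d$-th powers in $K$ is stable
under multiplication by $1+b^d$, for every $b\in K$.

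Now write $-1=b^d+a_1^d+\dots+a_n^d$ and put $c:=1+b^d$.
Then $-c\in\Sigma$, and $c\ne0$ because $s_d(K)>1$.
Multiplying $d-1$ times by $c$ gives $-c^d\in\Sigma$.
Hence $-1\in\Sigma$, a contradiction.
\end{proof}

To treat Pythagoras numbers we need some field extensions.
Fix $n\geq2$ and an even $d$.
For a field $F$ of characteristic $0$ and $a\in F^\times$, let $F_a$ be the function field of
the hypersurface $Y_a\subset\PP^n_F$ given by
$$
z_1^d+\dots+z_n^d=az_0^d.
$$
This hypersurface is smooth and geometrically irreducible, and $a$ is a sum of $n$ $d$-th
powers in $F_a$.

We shall use the following theorem of Karpenko and Merkurjev \cite[Theorem 4.1]{KM}.
For an anisotropic quadratic form $\psi$ of dimension at least $2$, write $i_1(\psi)$ for the
least positive Witt index of $\psi$ over the extensions of $F$.
If an anisotropic form $\phi$ becomes isotropic over the function field $F(\psi)$, then
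$\dim\phi-i_1(\phi)\geq\dim\psi-i_1(\psi)$.

\begin{lemma}
\label{extension}
The extension $F_a/F$ has the following properties.
\begin{enumerate}
\item
Every ordering of $F$ for which $a>0$ extends to $F_a$.
\item
Let $v$ be a valuation on $F$ with value group $\Gamma$, whose residue field $\kappa$ has
characteristic $0$ and satisfies $s_d(\kappa)\leq n-1$.
Then $v$ extends to a valuation on $F_a$ with residue field $\kappa$ and with a value group
$\Gamma'$ such that $\Gamma'/\Gamma$ is torsion-free.
\item
If $d\equiv2\pmod4$ and $a>0$ for some ordering of $F$, then every anisotropic quadratic form
of dimension $n$ over $F$ remains anisotropic over $F_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $Y_a$ has a point over a field $E\supset F$.
The completed local ring of $(Y_a)_E$ at this point is a power series ring over $E$ in $n-1$
variables.
Consequently $F_a$ embeds over $F$ in the iterated Laurent series field
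$$
E':=E((u_1))\dots((u_{n-1})).
$$

For (1), take for $E$ the real closure of $F$, in which $a$ is a $d$-th power.
The ordering of $E$ extends to $E'$.

For (2), take for $E$ the henselization of $F$.
It has value group $\Gamma$ and residue field $\kappa$.
Choose $c_2,\dots,c_n$ in its valuation ring such that $c_2^d+\dots+c_n^d$ has residue $-1$.
The polynomial $T^d+c_2^d+\dots+c_n^d$ has the simple root $1$ in $\kappa$, hence a non-zero
root $c_1$ in $E$.
Thus $[0:c_1:\dots:c_n]\in Y_a(E)$.
Composing the natural valuation of $E'$ with that of $E$, we get a valuation with residue
field $\kappa$ and value group $\Z^{n-1}\times\Gamma$.
Its restriction to $F_a$ is as required.

For (3), let $\phi$ be the given form, and let $\psi:=\langle1,\dots,1,-a\rangle$, of dimension
$n+1$.
Raising the coordinates to the power $d/2$ makes $F_a$ an extension of $F(\psi)$ of odd degree
$(d/2)^n$.
By Springer's theorem, it is enough to show that $\phi$ is anisotropic over $F(\psi)$.
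If $\psi$ is isotropic, this holds because $F(\psi)/F$ is purely transcendental.
If $\psi$ is anisotropic, then $i_1(\psi)=1$, since $\psi$ has Witt index $1$ over a real
closure of $F$ in which $a>0$.
So $\dim\psi-i_1(\psi)=n>\dim\phi-i_1(\phi)$, and the theorem of Karpenko and Merkurjev
applies.
\end{proof}

Before stating the theorem, we recall what was known.
For $d=2$, the finite levels are exactly the powers of $2$ by \cite{Pfister}.
Prestel \cite{Prestel} realized $2^k$ and $2^k+1$ as Pythagoras numbers of real fields, and
Hoffmann \cite{Hoffmann} realized all positive integers.
Fourth levels were studied by Parnami, Agrawal and Rajwade \cite{PAR}; see \cite{Chomicz} for
recent computations over local fields.
They need not be powers of $2$: for instance, $s_4(\mathbb{F}_{29})=3$ and $s_4(\Q_2)=15$.
To our knowledge, neither the set of $d$-th levels nor the set of $d$-th Pythagoras numbers of
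fields had been determined for any even $d>2$.
Our proof of part (2) below uses a tower of function fields, as in \cite{Hoffmann}.
For $d\equiv2\pmod4$ it is an adaptation of the quadratic case.
For $d$ divisible by $4$ it combines Corollary \ref{fermat} with the familiar device of a
valuation with non-real residue field (cf.\ \cite{Prestel} and \cite{KoMi}).

\begin{thm}
\label{main}
Let $n$ be a positive integer.
\begin{enumerate}
\item
There is a field $F$ such that $s_d(F)=n$ for all $d$ divisible by $4$.
For any single such $d$, there is a finitely generated extension of $\Q$ with $d$-th level $n$.
\item
For every even $d$, there is a real field $F$ with $p_d(F)=n$.
\end{enumerate}
\end{thm}

\begin{proof}
For $n=1$, take $\C$ and $\Q(e^{\pi i/d})$ in (1), and $\R$ in (2).
From now on $n\geq2$.

(1)
For $m\geq4$, put $K_m:=\R(X_{n,m!})$.
Raising the coordinates to the power $m+1$ is a surjective morphism
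$X_{n,(m+1)!}\to X_{n,m!}$, which embeds $K_m$ in $K_{m+1}$.
Let $F$ be the union of these fields.
By Corollary \ref{fermat}, each $K_m$ has fourth level $n$, so $s_4(F)=n$.
If $d$ is divisible by $4$, then $d$ divides some $m!$, and
$$
n=s_4(F)\leq s_d(F)\leq s_{m!}(K_m)=n.
$$
For a single $d$, the function field over $\Q$ of the hypersurface $x_0^d+\dots+x_n^d=0$ has
$d$-th level at most $n$.
Its level is exactly $n$, because it is a subfield of $\R(X_{n,d})$.

(2)
Choose an ordering of the field $F^{(0)}:=\R(x_1,\dots,x_n)$.
We build a chain of ordered fields $F^{(0)}\subset F^{(1)}\subset\cdots$ as follows.
Given $F^{(j)}$, well-order its positive elements.
For each such element $a$ in turn, replace the field $E$ obtained so far by $E_a$, extending
the ordering by Lemma \ref{extension}(1); at limit stages take unions.
The union of all these fields is $F^{(j+1)}$.
Let $F:=\bigcup_jF^{(j)}$.
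Every positive element of $F$ is a sum of $n$ $d$-th powers, so $p_d(F)\leq n$.
It remains to find a positive element $t$ which is not a sum of $n-1$ $d$-th powers.

Suppose first that $d\equiv2\pmod4$, and put $t:=x_1^2+\dots+x_n^2$.
By a theorem of Cassels \cite{Cassels}, $t$ is not a sum of $n-1$ squares in $F^{(0)}$.
The $n$-dimensional form $\langle1,\dots,1,-t\rangle$ is therefore anisotropic over $F^{(0)}$.
By Lemma \ref{extension}(3), it is anisotropic over $F$.
So $t$ is not a sum of $n-1$ squares in $F$, let alone of $n-1$ $d$-th powers.

Suppose now that $4$ divides $d$, and put $t:=x_1^d+\dots+x_n^d$.
Let $v$ be the discrete valuation on $F^{(0)}$ attached to an irreducible factor of $t$, and let
$\kappa$ be its residue field.
The polynomial $t$ is square-free, so $v(t)=1$.
We claim that $s_d(\kappa)=n-1$.
For $n=2$, the $d$-th power of the residue of $x_1/x_2$ is $-1$.
For $n\geq3$, the polynomial $t$ is irreducible and $\kappa$ is a simple transcendental
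extension of $\R(X_{n-1,d})$.
Such an extension does not change the $d$-th level, as one sees by clearing denominators and
taking leading coefficients.
The claim thus follows from Corollary \ref{fermat}.

Applying Lemma \ref{extension}(2) at each step of the construction, we extend $v$ to a
valuation on $F$ with residue field $\kappa$ and with a value group $\Gamma$ such that
$\Gamma/\Z$ is torsion-free.
In particular, $v(t)=1\notin d\,\Gamma$.
Assume that $t=z_1^d+\dots+z_{n-1}^d$ with $z_i\in F$, and let $z_j$ have the least value among
the $z_i$.
Since $s_d(\kappa)=n-1$, no non-trivial sum of $n-1$ $d$-th powers vanishes in $\kappa$.
Hence $t/z_j^d=\sum_i(z_i/z_j)^d$ is a unit, and $v(t)=d\,v(z_j)\in d\,\Gamma$.
This contradiction shows that $p_d(F)=n$.
\end{proof}

\end{document}
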